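\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{Def}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{note}[equation]{Note}
\renewcommand{\proofname}{\normalfont\textsc{Proof}}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\sif}{$\sigma$-field}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Exp}{Exp}

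\begin{document}

\title{Scaling limits of Fourier-Walsh spectra\\(a characterization)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which random compact sets in $\R^d$ are limits of
Fourier-Walsh spectra of discrete models converging to a noise. The
construction also gives black noises over $\R^d$ for every $d$, with
spectral sets of any Hausdorff dimension in $[0,d]$.
\end{abstract}

\section*{Introduction}

Attach independent random signs $\tau_z$ to the cells $z$ of a fine
mesh, and expand a function of the signs,
\[
f=\sum_A \hat f(A)\prod_{z\in A}\tau_z .
\]
If $\E f^2=1$, the numbers $\hat f(A)^2$ give the law of a random union
of cells, the spectral set of $f$. Tsirelson
\cite[Theorem~4.2]{frame} proved that, when a one-dimensional model
converges to a convolution semigroup, this set converges in distribution
to a spectral set $S$ of the limiting noise. He also showed that $S$ is
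Lebesgue-null and misses any given point almost surely.

The limit has been studied for particular models. It is a perfect set of
dimension $1/2$ for coalescing walks \cite{coefs,SF}, and of dimension
$3/4$ for planar percolation \cite{GPS}. Harris flows give noises with
spectral sets of any dimension in $(0,1/2]$ \cite{WW}. We ask for the
complete list of possible limits.

Our main result (Theorem~\ref{main}) gives that list in every dimension.
On the line it says, roughly, that a random closed set $S\subset[0,1]$
is a scaling limit of Fourier-Walsh spectra \emph{if and only if}
\begin{itemize}
\item $S$ is almost surely Lebesgue-null;
\item for each $t$, the joint law of $S\cap[0,t]$ and $S\cap[t,1]$ is
absolutely continuous with respect to the product of its marginals;
\item on the event $S\ne\emptyset$, the point $\min S$ has a conditional
density given $S-\min S$.
\end{itemize}
The new part is sufficiency. Random sets of this kind are known to
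produce continuous products of Hilbert spaces \cite{sets,Lie}. We need a
continuous product of probability spaces, and we build it in Sections 2
and~3. Section~4 applies the construction to black noises and to
spectral types. Scaling limits are defined in Section~5, more broadly
than in \cite{frame}, and the main theorem is stated there.

\section{Noises and admissible random sets}

Fix $d\ge1$. A \emph{wall} is a hyperplane $\{x_i=t\}$ in $\R^d$.
\emph{Elementary sets} form the Boolean algebra generated by the
half-spaces $\{x_i<t\}$; boxes and cubes are therefore half-open. An
elementary set is \emph{dyadic} if only binary-rational $t$ are used.

Let $\cC$ be the space of compact subsets of $\R^d$ with the Hausdorff
metric, $\emptyset$ being an isolated point. For measures on $\cC$, let
$\nu^u$ be the image of $\nu$ under $S\mapsto S+u$, and let $\nu*\nu'$
be the image of $\nu\otimes\nu'$ under $(S,S')\mapsto S\cup S'$. The
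events $\{S\subset E\}$, with $E$ elementary, are closed under
intersection and generate the Borel \sif. Hence they determine a finite
measure on $\cC$.

\begin{Def}\label{noise}
A \emph{noise} over $\R^d$ is a separable probability space
$(\Omega,\F,P)$ with sub-\sif s $\F_E$, indexed by elementary sets, and
a group $(T_u)_{u\in\R^d}$ of automorphisms (everything mod~$0$), such
that

(a) for disjoint $E,E'$, the \sif s $\F_E,\F_{E'}$ are independent and
generate $\F_{E\cup E'}$;

(b) the $\F_E$ with bounded $E$ generate $\F$;

(c) $T_u$ carries $\F_E$ to $\F_{E+u}$, and the action of $(T_u)$ on
$L^2$ is strongly continuous.
\end{Def}

Write $Q_E=\E(\,\cdot\mid\F_E)$. For $d=1$ the next lemma is the
spectral decomposition of \cite{unitary}.

\begin{lemma}\label{spec}
There is a unique projection-valued measure $\Pi$ on $\cC$ such that
$\Pi\{S\subset E\}=Q_E$ for all elementary $E$. Moreover,
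$\Pi\{S\cap W\ne\emptyset\}=0$ for every wall $W$.
\end{lemma}

\begin{proof}
Let $W=\{x_i=t\}$, $E_s^-=\{x_i<s\}$ and $E_s^+=\{x_i\ge s\}$. By
\ref{noise}(c), $Q_{E_s^\pm}$ is strongly continuous in $s$. If
$f^\pm\in L^2(\F_{E_t^\pm})$, then as $r\uparrow t$ and
$s\downarrow t$,
\[
Q_{E_r^-\cup E_s^+}(f^-f^+)=Q_{E_r^-}f^-\cdot Q_{E_s^+}f^+\to f^-f^+ .
\]
Thus $Q_{E_r^-\cup E_s^+}\to1$ strongly.

Partition $\R^d$ into the dyadic cubes of side $2^{-n}$ in $[-n,n)^d$
and one exterior cell. Then $L^2$ is the tensor product, over the cells,
of the spaces (constants)\,$\oplus$\,(functions of mean zero). Expanding
the product gives a projection-valued measure on families of cells; we
call the cells of the family occupied. These measures are consistent in
$n$, a cell being occupied exactly when one of its subcells is. Take
their projective limit. By \ref{noise}(b), almost everywhere the
exterior cell is eventually unoccupied.

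Let $S$ be the intersection over $n$ of the closures of the occupied
regions, and let $\Pi$ be the resulting measure on $\cC$. For dyadic $E$
(first bounded, then arbitrary by \ref{noise}(b)) we have
\[
\Pi\{S\subset\operatorname{int}E\}\le Q_E\le\Pi\{S\subset\overline E\}.
\]
Taking $E=E_r^-\cup E_s^+$ shows that $S$ misses $W$ almost everywhere.
Hence $Q_E=\Pi\{S\subset E\}$ for dyadic $E$. For other $E$, approximate
by dyadic sets from inside and outside.
\end{proof}

The \emph{spectral measure} of $f\in L^2$ is
$\nu_f=\|\Pi(\cdot)f\|^2$. The \emph{spectral type} of the noise is the
class of measures having the same null sets as $\Pi$. It contains
$\sum_k2^{-k}\nu_{f_k}$ for every orthonormal basis $(f_k)$. If
$f'\in L^2(\F_E)$ and $f''\in L^2(\F_{E^c})$, then
$Q_D(f'f'')=Q_Df'\cdot Q_Df''$ for all elementary $D$, and therefore
\begin{equation}\label{prod}
\nu_{f'f''}=\nu_{f'}*\nu_{f''} .
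\end{equation}

\begin{Def}\label{adm}
A probability measure $\nu$ on $\cC$, the law of a random set $S$, is
\emph{admissible} if

(A1) $S$ misses any given wall almost surely;

(A2) for every half-space $E=\{x_i<t\}$, the law of
$(S\cap E,S\setminus E)$ is absolutely continuous with respect to the
product of its marginals;

(A3) $\nu^u\to\nu$ in total variation as $u\to0$.

\noindent A probability measure $M$ on $\cC$ is \emph{factorizing} if it
satisfies (A1), is equivalent to all its shifts, and for every
elementary $E$ the law of $(S\cap E,S\setminus E)$ is equivalent to the
product of its marginals.
\end{Def}

The second notion is the version for compact sets of the stationary
factorizing measure types of \cite{Lie}. To check (A2) it is enough to
have absolute continuity with respect to some product measure, or a
countable sum of such measures.

The \emph{position} of a nonempty $S$ is its lexicographically least
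point $a$, and its \emph{shape} is $S-a$. On nonempty sets,
$\int\nu^u\,du$ is the product of Lebesgue measure and the law of the
shape. Condition (A3) is equivalent to
\begin{equation}\label{A3}
\nu\ll\int\nu^u\,du ,
\end{equation}
that is, to the position having a density given the shape. Indeed, under
(A3) a set that is $\nu^u$-null for almost all $u$ is $\nu$-null. The
converse is the continuity of translations in $L^1$.

Under (A3), condition (A1) holds if and only if the projections of $S$
to the coordinate axes are almost surely Lebesgue-null. This follows
from Fubini's theorem, because the probability of meeting $\{x_i=t\}$ is
continuous in $t$. So for $d=1$ admissibility is the list of conditions
in the introduction.

\begin{lemma}\label{nec}
The spectral type of a noise is factorizing. A probability measure that
is absolutely continuous with respect to a factorizing one is
admissible.
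\end{lemma}

\begin{proof}
The type satisfies (A1) by Lemma~\ref{spec} and is invariant under
shifts by \ref{noise}(c). For the product property, apply \eqref{prod}
to the tensor product of orthonormal bases of $L^2(\F_E)$ and
$L^2(\F_{E^c})$.

Let $\nu\ll M$ with $M$ factorizing. Then (A1) and (A2) are clear. Also
$\nu\ll M\ll\int M^u\,du$, and (A3) follows from the continuity of
translations in~$L^1$.
\end{proof}

Call a closed subspace $\cL\subset L^2$ \emph{split} if, for every
elementary $E$, it is the closed span of some products $f'f''$ with
$f'\in\cL\cap L^2(\F_E)$ and $f''\in\cL\cap L^2(\F_{E^c})$.

\begin{lemma}\label{split}
Let $\cL_1,\dots,\cL_p$ be split subspaces that generate independent
\sif s, and let $f_i\in\cL_i$. Then
$\nu_{f_1\cdots f_p}=\nu_{f_1}*\dots*\nu_{f_p}$.
\end{lemma}

\begin{proof}
Fix $E$. If $f_i=f_i'f_i''$ as above, then
$Q_Ef_i=f_i'\,\E f_i''\in\cL_i$, and
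\[
Q_E\prod f_i=\prod f_i'\cdot\E\prod f_i''=\prod Q_Ef_i .
\]
By independence $\|\prod f_i\|=\prod\|f_i\|$, so both statements extend
to all $f_i\in\cL_i$ by linearity and continuity. Taking norms gives
$\nu_{f_1\cdots f_p}\{S\subset E\}=\prod\nu_{f_i}\{S\subset E\}$.
\end{proof}

\section{Clusters and colours}

Let $n\ge1$. Two points of a compact set belong to the same
\emph{$n$-cluster} if they are joined by a finite chain of points of the
set with steps at most $2^{-n}$. There are finitely many $n$-clusters.
They are compact, and their mutual distances exceed $2^{-n}$. Each is a
union of $(n+1)$-clusters.

Clusters give a large supply of admissible laws.

\begin{example}\label{jitter}
Let $K\subset\R^d$ be a nonempty compact set whose projections to the
axes are Lebesgue-null, and let $0<\eps<1$. For each $n$ and each
$n$-cluster $C$ of $K$, take an independent vector $\xi_{n,C}$, uniform
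in the ball of radius $\de_n>0$ about the origin, where
$\sum_{m\ge n}\de_m\le\eps2^{-n-1}$. Put
\[
\Phi(x)=x+\sum_n\xi_{n,C_n(x)}\qquad(x\in K),
\]
where $C_n(x)$ is the $n$-cluster containing $x$. Considering the first
$n$ that separates $x$ from $y$, we get
\[
|\Phi(x)-x|\le\eps,\qquad|\Phi(x)-\Phi(y)-(x-y)|\le\eps|x-y| .
\]
If $\de_n$ decreases fast enough, the law of $S=\Phi(K)$ is admissible.

Indeed, shifting $S$ by $u$ amounts to adding $u$ to every $\xi_{1,C}$,
which gives (A3). The first $n$ terms of the series merely translate the
$n$-clusters. So if the later $\de_m$ are small enough, every projection
of $S$ has measure less than $1/n$. Doing this for all $n$ gives (A1).

The images $\Phi(C)$ of the $n$-clusters are independent random sets,
translated by vectors that are independent of these sets and have a
joint density. Their joint law is therefore absolutely continuous with
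respect to a product measure. Since $K$ is totally disconnected, the
diameters of its $n$-clusters tend to $0$. So almost surely, for some
$n$, each $\Phi(C)$ lies on one side of a given wall. This leaves
countably many cases, and (A2) follows.
\end{example}

For the rest of this section fix an admissible $\nu$, the law of $S$.
Let $\cD$ be the countable family of bounded dyadic elementary sets, and
let $\nu_B$ be the law of $S\cap B$. Choose weights $p_B>0$ $(B\in\cD)$
with sum~$1$, let $\gamma$ be the standard Gaussian measure on $\R^d$,
and put
\begin{equation}\label{sharp}
\kappa=\sum_Bp_B\int\nu_B^u\,\gamma(du),\qquad
\nu^\sharp=\sum_{k\ge0}2^{-k-1}\kappa^{*k} ,
\end{equation}
where $\kappa^{*0}=\de_\emptyset$. Thus $\nu^\sharp$ describes a finite
union of independent, randomly shifted portions of $S$.

Let $\la$ be the restriction of $\sum_Bp_B\int\nu_B^u\,du$ to nonempty
sets. It is the product of Lebesgue measure on positions and a finite
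measure on shapes, and $\la\ll\kappa$.

Let $\cK_n\subset\cC$ consist of the sets with exactly one $n$-cluster.
For a measure $\alpha$ on $\cK_n$, restrict $\alpha^{\otimes m}/m!$ to
the $m$-tuples with mutual distances greater than $2^{-n}$, take the
image under union, and sum over $m\ge0$. The term $m=0$ is
$\de_\emptyset$. Call the result $\Exp_n(\alpha)$, and define
\[
\la_n=\la|_{\cK_n},\qquad\La_n=\Exp_n(\la_n).
\]
The measure $\La_n$ is $\sigma$-finite and invariant under shifts, and
$\La_n$-almost every set misses any given wall.

\begin{lemma}\label{dom}
For every $n$ we have $\nu\ll\La_n$ and $\la\ll\La_n$. If $g_n$ is the
density of $\la_n$ with respect to $\La_{n+1}|_{\cK_n}$, then
\begin{equation}\label{dens}
\La_n(dS)=\prod_Cg_n(C)\;\La_{n+1}(dS),
\end{equation}
where $C$ runs over the $n$-clusters of $S$.
\end{lemma}

\begin{proof}
First we show that $\nu_B\ll\la$ on nonempty sets. Let $\cN$ be a
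$\la$-null family of nonempty sets, and let $u$ have law $\gamma$ and be
independent of $S$. Almost surely $S+u$ misses $\partial B$, so
$(S+u)\cap B=(S\cap B')+u$ for some $B'\in\cD$. For each fixed $B'$ the
right side lies in $\cN$ with probability~$0$. Hence so does
$(S+u)\cap B$, and by \eqref{A3} so does $S\cap B$.

Next, if a box is cut by a wall, the two parts of $S$ in the box have a
joint law that is absolutely continuous with respect to the product of
its marginals. This follows from (A2) by intersecting with the box. By
successive cuts, the same holds for the parts of $S$ in the cells of any
finite grid. So for disjoint $B_1,\dots,B_m\in\cD$, the law of
$(S\cap B_i)_i$ is absolutely continuous with respect to
$\bigotimes_i\nu_{B_i}$.

Almost surely, the $n$-clusters of $S\cap B$ are compact and relatively
open in $S$. They are therefore $S\cap B_1,\dots,S\cap B_m$ for some
disjoint $B_i\in\cD$. On each of these countably many events, their law
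is absolutely continuous with respect to $\la_n^{\otimes m}$, by the two
preceding paragraphs. Thus $\nu_B\ll\La_n$. This gives $\nu\ll\La_n$
since $S$ is bounded, and $\la\ll\La_n$ since $\La_n$ is invariant under
shifts.

Finally, grouping the $(n+1)$-clusters into $n$-clusters shows that
$\La_{n+1}=\Exp_n(\La_{n+1}|_{\cK_n})$. The factorials match because $q$
labelled objects can be divided into ordered groups of sizes
$q_1,\dots,q_m$ in $q!/(q_1!\cdots q_m!)$ ways. This proves
\eqref{dens}.
\end{proof}

Let $N_1,N_2,\dots$ be positive integers, to be chosen in Section~3. The
\emph{colours} of level $n$ are the elements of
$A_n=\prod_{l<n}\{1,\dots,N_l\}$; there is just one colour of level~$1$.
Let $H_n$ be the real $L^2$ space of pairs consisting of a set $S$ and a
colouring of its $n$-clusters by $A_n$. The measure is $\La_n$ for $S$
and counting measure for the colouring. We use three kinds of subspaces:
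\begin{itemize}
\item $H_n'=L^2(\cK_n\times A_n)$, the functions supported on sets with
one cluster;
\item $H_n(E)$, the functions supported on $\{S\subset E\}$;
\item $H_n^{l,c}$ for $l<n$, the functions that vanish unless the colour
of every cluster has $l$-th coordinate $c$.
\end{itemize}
The unit vector $\one_\emptyset$ lies in all $H_n(E)$ and $H_n^{l,c}$.
Shifts $h\mapsto h^u$ act on $H_n$ by translating the positions of the
clusters, hence strongly continuously.

If $\dist(E,E')>2^{-n}$, then $H_n(E\cup E')=H_n(E)\otimes H_n(E')$
through the \emph{separated product}
\[
(h\cdot k)(S)=h(S\cap E)\,k(S\cap E')\qquad(S\subset E\cup E'),
\]
where colours are omitted from the notation. A \emph{monomial} is a
separated product $h_1\cdots h_m$ of elements of $H_n'$; for $m=0$ it is
$\one_\emptyset$. Monomials span a dense subspace of $H_n$, because the
clusters of any $S$ can be enclosed in sets from $\cD$ with mutual
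distances greater than $2^{-n}$.

Define $V_n:H_n\to H_{n+1}$ as follows. The function $V_nh$ vanishes
unless, within each $n$-cluster $C$, all $(n+1)$-clusters have the same
colour $(a_C,c_C)\in A_n\times\{1,\dots,N_n\}$. In that case its value
is
\[
h\bigl(S,(a_C)_C\bigr)\prod_C\sqrt{g_n(C)/N_n}\,.
\]
By \eqref{dens}, $V_n$ is an isometry. It commutes with shifts and with
multiplication by functions of $S$. It preserves separated products and
maps $H_n^{l,c}$ into $H_{n+1}^{l,c}$. On the one-cluster subspace,
\begin{equation}\label{sum}
V_nk=N_n^{-1/2}\sum_{c=1}^{N_n}V_n^ck\qquad(k\in H_n'),
\end{equation}
where $V_n^c:H_n'\to H_{n+1}^{n,c}$ is the isometry that multiplies by
$\sqrt{g_n}$ and appends $c$ to the colour.

We identify $H_n$ with $V_nH_n$, and let $H$, $H(E)$ and $H^{l,c}$ be
the completions of the corresponding increasing unions.

\begin{lemma}\label{total}
Let $E,E'$ be disjoint elementary sets. The separated products
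$h\cdot k$ (of all levels) with $h\in H(E)$, $k\in H(E')$ span a dense
subspace of $H(E\cup E')$. The same holds if all three spaces are
intersected with $H^{l,c}$.
\end{lemma}

\begin{proof}
Remove from $E$ and $E'$ slabs of width $\de$ centred on the finitely
many walls that define them. This leaves elementary sets $E_\de,E'_\de$
at positive distance. Almost every $S$ misses these walls, so any vector
of $H_n(E\cup E')$ is the limit, as $\de\to0$, of its restrictions to
$\{S\subset E_\de\cup E'_\de\}$. For large $m$, such a restriction lies
in $H_m(E_\de)\otimes H_m(E'_\de)$. Both steps respect the condition on
colours.
\end{proof}

\section{A noise with a prescribed spectrum}

We now turn $H$ into a space of random variables. At level $n$, each
coloured cluster is treated as one point of a Gaussian white noise. By
\eqref{sum}, passing to level $n+1$ replaces a Gaussian variable by a
normalized sum of many independent variables, and this barely changes
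its law. The idea of obtaining a noise from an infinite hierarchy of
scales goes back to Tsirelson and Vershik \cite{TV}.

Let $\Gamma_n$ be a centred Gaussian process on $H_n'$ with covariance
$\langle h,k\rangle$, defined on its own probability space. A function
$h\in H_n$ supported on sets with $m$ clusters is a symmetric function
of $m$ coloured clusters; extend it by zero to tuples that are not
separated. Let $J_nh$ be its multiple Wiener-It\^o integral divided by
$m!$. This defines a linear isometry $J_n:H_n\to L^2$ such that
\[
J_n(h_1\cdots h_m)=\Gamma_n(h_1)\cdots\Gamma_n(h_m)
\]
for monomials. The restrictions of $\Gamma_n$ to disjoint families of
coloured clusters are independent, and $\la_n$ is invariant under
shifts. So we have:

(J1) $J_n\one_\emptyset=1$, and $J_n(h\cdot k)=J_nh\,J_nk$ for separated
products;

(J2) $J_nH_n(E)$ and $J_nH_n(E')$ are independent for disjoint $E,E'$;

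(J3) for each $l<n$, the spaces $J_nH_n^{l,c}$, $c=1,\dots,N_l$, are
independent;

(J4) the law of the process $(J_nh^u)_h$ does not depend on $u$.

To control nonlinear functions of these variables we use a product
familiar from McLeish's proof of the central limit theorem \cite{McL}.
For $k\in H_n'$ and $m>n$, put
\[
Z_m(n,k)=e^{-\|k\|^2/2}\prod_{c=1}^{N_n}
\bigl(1+iN_n^{-1/2}J_mV_n^ck\bigr).
\]
By (J3),
\begin{equation}\label{Z}
\E|Z_m(n,k)|^2=e^{-\|k\|^2}\bigl(1+\|k\|^2/N_n\bigr)^{N_n},
\end{equation}
which does not depend on $m$.

Let $\rho_2$ be the quadratic Wasserstein metric on laws in $\R^p$ with
finite second moment. It is complete, and convergence in $\rho_2$ means
weak convergence together with convergence of second moments.

\begin{lemma}\label{clt}
Fix $N_1,\dots,N_{n-1}$ and let $N_n\to\infty$. Then

(a) for $h_1,\dots,h_p\in H_n$, the law of $(J_{n+1}h_j)_j$ converges in
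$\rho_2$ to the law of $(J_nh_j)_j$;

(b) for $k\in H_n'$, $\;\|\exp(iJ_{n+1}k)-Z_{n+1}(n,k)\|\to0$.
\end{lemma}

\begin{proof}
Write $N=N_n$ and $Y_c(k)=J_{n+1}V_n^ck$. The processes $Y_1,\dots,Y_N$
on $H_n'$ are independent and centred, with covariance
$\langle k,k'\rangle$. They have a common law, which does not depend
on~$N$.

(a) For vectors in $H_n'$, use \eqref{sum} and the central limit
theorem. Weak convergence for monomials and their linear combinations
then follows from (J1). Second moments agree, since $J_n$ and $J_{n+1}$
are isometries. For the same reason the conclusion extends to the
closure $H_n$.

(b) Let $\theta(y)=e^{-iy}(1+iy)$. Then $\theta'(y)=ye^{-iy}$, so
$|\theta(y)-1|\le y^2/2$, and $\theta(y)-1\sim y^2/2$ as $y\to0$. By
dominated convergence,
$N\bigl(\E\,\theta(N^{-1/2}Y_1(k))-1\bigr)\to\|k\|^2/2$. Hence
\[
\E\bigl(e^{-iJ_{n+1}k}Z_{n+1}(n,k)\bigr)
=e^{-\|k\|^2/2}\bigl(\E\,\theta(N^{-1/2}Y_1(k))\bigr)^N\to1 .
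\]
Also $\E|Z_{n+1}(n,k)|^2\to1$ by \eqref{Z}. Expanding the square
gives~(b).
\end{proof}

\begin{theorem}\label{real}
For every admissible $\nu$ there are a noise over $\R^d$ and a real
$f\in L^2$ such that

(a) $\nu_f=\nu$;

(b) every spectral measure of the noise is absolutely continuous with
respect to $\nu^\sharp$.
\end{theorem}

\begin{proof}
\emph{Choice of $N_n$.} Suppose that $N_1,\dots,N_{n-1}$ are chosen, so
that $H_n$ is defined. Fix a dense sequence in $H_n$. Let
$D_n\subset H_n$ consist of the first $n$ terms of each of the sequences
fixed in $H_1,\dots,H_n$.

The exponentials $e^{i\Gamma_n(k)}$ span a dense subspace of the $L^2$
space of $\Gamma_n$. So for each $h\in D_n$ we can fix finitely many
numbers $a_j$ and vectors $k_j\in H_n'$, depending on $n$ and $h$, with
$\|e^{iJ_nh}-\sum_ja_je^{iJ_nk_j}\|<1/n$. We shall arrange that
\begin{equation}\label{keep}
\Bigl\|e^{iJ_mh}-\sum_ja_jZ_m(n,k_j)\Bigr\|<\frac1n
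\qquad(h\in D_n)
\end{equation}
for all $m>n$. Take $N_n$ so large that

(i) the laws of $(J_{n+1}h)_{h\in D_n}$ and $(J_nh)_{h\in D_n}$ are
within $2^{-n}$ in $\rho_2$;

(ii) \eqref{keep} holds for $m=n+1$;

(iii) the inequalities \eqref{keep} of all levels $l<n$, which hold for
$m=n$ by induction, hold also for $m=n+1$.

Lemma~\ref{clt} gives (i) and (ii) for large $N_n$. In (iii) there are
finitely many strict inequalities. Each concerns a fixed continuous
function of the images under $J_m$ of finitely many vectors of $H_n$. As
$N_n\to\infty$, the joint law of these images for $m=n+1$ converges to
that for $m=n$. By \eqref{Z}, the second moments of the variables
$Z_{n+1}(l,k_j)$ equal those of their limits in law, so their squared
moduli are uniformly integrable. Hence the norms in \eqref{keep}
converge, and (iii) holds for large $N_n$.

\emph{The limit.} The set $D=\bigcup_nD_n$ is dense in $H$. By (i), the
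finite-dimensional laws of the variables $J_mh$, $h\in D$, converge in
$\rho_2$ as $m\to\infty$. Let $(Jh)_{h\in D}$ be the coordinate process
on $\Omega=\R^D$ with the limiting laws. Then
$\E(Jh\,Jk)=\langle h,k\rangle$, so $J$ extends to a linear isometry
$H\to L^2(\Omega)$.

By approximation, the law of $(J_mh_j)_j$ converges in $\rho_2$ to that
of $(Jh_j)_j$ for all $h_1,\dots,h_p\in\bigcup_nH_n$. Properties
(J1)--(J4) are preserved under convergence in law. So they hold for $J$,
with $H(E)$ and $H^{l,c}$ in place of $H_n(E)$ and $H_n^{l,c}$.

Let $\F_E$ be generated by $JH(E)$. Condition \ref{noise}(a) follows
from (J2), (J1) and Lemma~\ref{total}. Condition \ref{noise}(b) holds
because the union of the $H(E)$ with bounded $E$ is dense in $H$. By
(J4), the maps $Jh\mapsto Jh^u$ define a group of automorphisms of
$\Omega$. It acts continuously on bounded continuous functions of
finitely many $Jh$, hence on $L^2$. This gives \ref{noise}(c), and we
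have a noise.

(a) For a separated product with $h\in H(E)$ and $k\in H(E^c)$,
\[
Q_EJ(h\cdot k)=Jh\;\E Jk=\langle k,\one_\emptyset\rangle\,Jh
=J\bigl(\one_{\{S\subset E\}}\,h\cdot k\bigr).
\]
By Lemma~\ref{total}, $Q_EJh=J(\one_{\{S\subset E\}}h)$ for all
$h\in H$. Therefore
\begin{equation}\label{nuJ}
\nu_{Jh}(dS)=\sum_{\text{colourings }a}h(S,a)^2\,\La_n(dS)
\qquad(h\in H_n).
\end{equation}
By Lemma~\ref{dom}, $h_0=(d\nu/d\La_1)^{1/2}$ is a well-defined element
of $H_1$. Take $f=Jh_0$.

(b) The complex variables $F\in L^2$ with $\nu_F\ll\nu^\sharp$ form a
closed subspace $\cL$, namely the common kernel of the projections
$\Pi(\cN)$ with $\nu^\sharp(\cN)=0$. Define $Z(n,k)$ like $Z_m(n,k)$,
with $J$ in place of $J_m$. It is a linear combination of products of
the variables $JV_n^ck$ with distinct $c$.

By \eqref{nuJ}, the spectral measure of each such factor is
$\sum_ak(\cdot,a)^2\la_n\ll\kappa$. The spaces $JH^{n,c}$ are
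independent by (J3), and split by (J1) and Lemma~\ref{total}. So
Lemma~\ref{split} gives $Z(n,k)\in\cL$.

Let $m\to\infty$ in \eqref{keep}. By Fatou's lemma for convergence in
law, $e^{iJh}$ is within $1/n$ of $\cL$ for every $h\in D_n$. The sets
$D_n$ increase, so $e^{iJh}\in\cL$ for all $h\in D$, and then for all
$h\in H$. These exponentials span a dense subspace of $L^2$. Hence
$\cL=L^2$.
\end{proof}

\section{Black noises and spectral types}

A variable $f\in L^2$ is \emph{linear} if $Q_{E\cup E'}f=Q_Ef+Q_{E'}f$
for all disjoint $E,E'$. By Lemma~\ref{spec}, this means that $\nu_f$ is
concentrated on one-point sets. A nontrivial noise is \emph{black} if
its only linear variable is $0$.

\begin{corollary}\label{black}
For every $d\ge1$ and every $\alpha\in[0,d]$ there is a black noise over
$\R^d$ such that almost every nonempty spectral set is perfect and has
Hausdorff dimension $\alpha$. In particular, there is a continuum of
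pairwise non-isomorphic black noises over $\R^d$.
\end{corollary}

\begin{proof}
Take a symmetric Cantor set in $\R$ of measure zero whose Hausdorff and
box dimensions both equal $\alpha/d$, and let $K$ be its $d$-th
Cartesian power. Every nonempty clopen subset of $K$ is perfect and has
dimension $\alpha$. Apply Theorem~\ref{real} to Example~\ref{jitter}. By
\ref{real}(b), almost every spectral set is a finite union of
bi-Lipschitz images of such subsets. The spectral type is invariant
under isomorphism, so different $\alpha$ give different noises.
\end{proof}

\begin{note}
Black noises over the plane arise from percolation \cite{SS}, the
Brownian web \cite{EF} and the directed landscape \cite{GGH}. Examples
in higher dimensions are asked for in \cite{EF}; we know of no earlier
one.
\end{note}

\begin{note}
Question 6d4 of \cite{SF} asks whether a noise over $\R$ with no black
sub-noise must have at most countable spectral sets. The answer is no.
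Apply Theorem~\ref{real} to Example~\ref{jitter}, with $K$ the ternary
Cantor set together with the midpoints of its gaps. The spectral set of
$f$ is uncountable. Every nonempty portion in \eqref{sharp} has an
isolated point, which the other, independent portions miss almost
surely. So almost no nonempty spectral set is perfect, whereas the
spectral sets of a black sub-noise would be perfect
\cite[Sect.~6d]{SF}.
\end{note}

By Theorem~\ref{real}, every factorizing measure is absolutely
continuous with respect to the spectral type of some noise. Can it
always be the whole type? For continuous products of Hilbert spaces the
answer is yes \cite{Lie}. For noises there is an obstruction.

\begin{theorem}\label{types}
(a) Every factorizing $M$ with $M*M\ll M$ represents the spectral type
of a noise. These measures represent exactly the types of the noises
that are isomorphic to the product of two independent copies of
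themselves.

(b) For $d=1$ there is a factorizing $M$ that does not represent the
spectral type of any noise.
\end{theorem}

\begin{proof}
(a) Choose a bounded box $B$ with $M\{S\subset B\}>0$. Shifting gives
$M\{S\cap B=\emptyset\}>0$, and then the product property gives
$M\{\emptyset\}>0$. Using the product property again, the law of
$S\cap E$ is absolutely continuous with respect to $M$ for every
elementary $E$.

The measure $\nu=M$ is admissible by Lemma~\ref{nec}. For this $\nu$ we
have $\kappa\ll M$ by the above, and so $\nu^\sharp\ll M$.
Theorem~\ref{real} gives a noise of type $M$. By Lemma~\ref{split}, the
product of countably many independent copies of it has the same type,
and this product is isomorphic to its square. The converse follows from
Lemmas \ref{nec} and~\ref{split}.

(b) Construct Cantor sets $K_1,K_2$ from $[0,1]$. At step $k$, remove
from each remaining interval its middle fifth for one of the two sets,
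and its middle seventh for the other. Let $\ell_{i,k}$ be the length of
the intervals of $K_i$ after step $k$. Exchange the roles of the two
sets after longer and longer runs, so that $\ell_{1,k}/\ell_{2,k}$ has
lower limit $0$ and upper limit $\infty$.

Let $b(S,\de)$ be the number of intervals $[j\de,(j+1)\de)$ that meet
$S$, and put $b_i(\de)=b(K_i,\de)$. Then $b_i(\de)\asymp2^k$ for
$\ell_{i,k+1}<\de\le\ell_{i,k}$. Since $\ell_{i,k+1}/\ell_{i,k}$ is
$2/5$ or $3/7$, it follows that
\begin{equation}\label{osc}
\liminf_{\de\to0}\frac{b_1(\de)}{b_2(\de)}
=\liminf_{\de\to0}\frac{b_2(\de)}{b_1(\de)}=0 .
\end{equation}
A \emph{piece of kind $i$} is a bi-Lipschitz image $P$ of a nonempty
clopen subset of $K_i$. It satisfies $b(P,\de)\asymp b_i(\de)$ as
$\de\to0$.

Let $\nu_i$ be the law given by Example~\ref{jitter} for $K_i$, with
$\eps=1/10$. Any two possible values $S_1,S_2$ of these random sets
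intersect. To see this, use Newhouse's gap lemma \cite[Sect.~4.2]{PT}:
two Cantor sets in $\R$ intersect if the product of their thicknesses
exceeds $1$ and neither lies in a component of the complement of the
other. The gaps of $K_i$ shrink by a factor of at most $3/5$ at each
step, and each gap is flanked by two intervals of its step that are at
least twice as long. The map $\Phi$ is increasing and multiplies
distances by factors between $0.9$ and $1.1$. So $S_i$ has thickness at
least $18/11$. Its convex hull contains $[0.1,0.9]$ and its gaps are
shorter than $1/4$, so the gap lemma applies.

Consequently,
\begin{equation}\label{notunion}
S_1\cup S_2\text{ is not a finite disjoint union of pieces.}
\end{equation}
Otherwise the piece containing a common point of $S_1$ and $S_2$ would
be relatively open in $S_1\cup S_2$. It would then contain pieces of
both kinds, contrary to \eqref{osc}.

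Form the measures $\La_n$ for the admissible law
$\nu=(\nu_1+\nu_2)/2$, and let $M$ be a probability measure with the
same null sets as $\sum_n\La_n$. It satisfies (A1) and is equivalent to
its shifts. For elementary $E$, on the event
$\dist(S\cap E,S\setminus E)>2^{-n}$, the measure $\La_n$ agrees with
the product of its restrictions to $\{S\subset E\}$ and
$\{S\subset E^c\}$. These events increase to a set of full measure, and
$\La_n\ll\La_{n+1}$. Hence $M$ is factorizing. Also $\nu_i\ll M$, and
$M$-almost every set is a finite disjoint union of pieces.

Suppose that a noise has type $M$. We separate the two kinds by erasing
random small intervals, a device from \cite[Sect.~6]{SF}. Choose
$\de_j\to0$ with $b_1(\de_j)/b_2(\de_j)\to0$, and put
\[
p_j=\bigl(b_1(\de_j)b_2(\de_j)\bigr)^{-1/2},\qquad
\cC_1=\{S:p_j\,b(S,\de_j)\to0\}.
\]
A finite union of pieces belongs to $\cC_1$ if all the pieces are of
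kind~$1$; otherwise $p_jb(S,\de_j)\to\infty$.

Obtain $E_j$ from $\R$ by erasing each interval of the $\de_j$-grid in
$[-j,j]$ independently with probability $p_j$. For fixed $S$ and large
$j$, the probability that $S\subset E_j$ is $(1-p_j)^{b(S,\de_j)}$. So
the averages of the operators $Q_{E_j}$ converge strongly to
$\Pi(\cC_1)$. This orthogonal projection therefore preserves positivity
and constants, and such a projection is a conditional expectation
\cite{Bah}. Define $\cC_2$ in the same way with the kinds exchanged;
then $\Pi(\cC_2)$ is a conditional expectation too.

The product $\Pi(\cC_1)\Pi(\cC_2)=\Pi\{\emptyset\}$ is the expectation,
so the two \sif s are independent. A union of two sets belongs to
$\cC_i$ exactly when both sets do. Hence \eqref{prod} shows that the
range of $\Pi(\cC_i)$ is split.

Since $\nu_i\ll M$, this range contains a unit vector $f_i$ whose
spectral measure is concentrated on the possible values of $S_i$. By
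Lemma~\ref{split}, $\nu_{f_1f_2}$ is a probability measure concentrated
on unions $S_1\cup S_2$. By \eqref{notunion} it is singular to $M$, a
contradiction.
\end{proof}

\begin{note}
We do not know whether $M*M\ll M$ holds for the spectral type of every
noise. So Theorem~\ref{types} falls short of describing all spectral
types.
\end{note}

\section{Scaling limit}

For each $n$, attach independent random elements to the dyadic cubes of
side $2^{-n}$, called \emph{cells}. Let $\F_E^{(n)}$ be generated by the
elements attached to the cells in $E$, and let $Q_E^{(n)}$ be the
corresponding conditional expectation. Put $I=[0,1)^d$.

The \emph{spectral set} of a unit vector $f\in L^2(\F_I^{(n)})$ is the
random union of cells whose probability of lying in a given union of
cells $E$ is $\|Q_E^{(n)}f\|^2$. For random signs it is the
Fourier-Walsh spectral set of the introduction. We take its closure when
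regarding it as an element of $\cC$.

\begin{Def}\label{conv}
Let $G$ be a separable metric space. A \emph{discrete model} of mesh
$2^{-n}$ assigns a $G$-valued, $\F_B^{(n)}$-measurable variable
$X_B^{(n)}$ to each bounded box $B$ made of cells. A sequence of such
models \emph{converges to a noise} if the noise carries $G$-valued
variables $X_B$, indexed by bounded dyadic boxes, such that

(a) $\F_B$ is generated by the $X_{B'}$ with $B'\subset B$;

(b) the finite-dimensional laws of $(X_B^{(n)})_B$ converge weakly to
those of $(X_B)_B$.

\noindent An \emph{observable} is then a Borel function $\psi:G\to\R$,
continuous almost everywhere for the law of $X_I$, such that
\[
c_n=\E\,\psi(X_I^{(n)})^2\to\E\,\psi(X_I)^2=1 .
\]
\end{Def}

For bounded $\psi$ the convergence of $c_n$ is automatic. Let $S_n$ be
the spectral set of $c_n^{-1/2}\psi(X_I^{(n)})$.

\begin{theorem}\label{main}
(a) If discrete models converge to a noise and $\psi$ is an observable,
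then the law of $S_n$ converges weakly on $\cC$ to $\nu_{\psi(X_I)}$.

(b) The limit is admissible.

(c) Conversely, every admissible law on the compact subsets of $[0,1]^d$
is such a limit. The models can be chosen to have a single equiprobable
sign in each cell and to commute with lattice shifts, and $\psi$ can be
chosen continuous.

(d) The limits obtained from these models with bounded continuous $\psi$
are dense, in total variation, among the admissible laws on the compact
subsets of $[0,1]^d$.
\end{theorem}

\begin{proof}
(a) Put $f=\psi(X_I)$ and $f_n=\psi(X_I^{(n)})$. Divide $I$ into dyadic
cubes $B_j$ of side $2^{-l}$, and let $E$ be a union of some of them.
Given $\eps>0$, conditions \ref{noise}(a) and \ref{conv}(a) provide a
finite sum $g=\sum_a\prod_jg_{a,j}$ with $\|f-g\|<\eps$, where $g_{a,j}$
is a bounded continuous function of finitely many $X_B$ with
$B\subset B_j$. Let $g_n$ be the same expression in the variables
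$X_B^{(n)}$.

The pair $(f_n,g_n)$ converges in law to $(f,g)$, the $g_n$ are
uniformly bounded, and $\|f_n\|\to\|f\|$. Hence
$\|f_n-g_n\|\to\|f-g\|$. Further,
\[
\|Q_Eg\|^2=\sum_{a,a'}\ \prod_{B_j\subset E}\E(g_{a,j}g_{a',j})
\prod_{B_j\not\subset E}\E g_{a,j}\,\E g_{a',j},
\]
and the same formula holds for $g_n$. So
$\|Q_E^{(n)}g_n\|\to\|Q_Eg\|$. As $\eps$ is arbitrary,
$\|Q_E^{(n)}f_n\|\to\|Q_Ef\|$.

By inclusion-exclusion, the family of cubes $B_j$ containing a cell of
$S_n$ converges in law to the family of cubes met by a set with law
$\nu_f$. Each of these sets is within Hausdorff distance
$\sqrt d\,2^{-l}$ of the closed union of its cubes. Letting
$l\to\infty$ proves (a).

(b) This is Lemma~\ref{nec}.

(c) Let $\nu$ be the given law, and take the noise constructed for
Theorem~\ref{real}. By (A1), $h_0\in H_1(I)$. For each bounded dyadic
box $B$, choose a sequence $(h_{B,j})_{j\ge1}$ in $\bigcup_nH_n(B)$ that
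is dense in $H(B)$. Do this for one box from each class of translates
and extend by shifts, taking $h_{I,1}=h_0$. Let $G=\R^\infty$, let
$X_B=(Jh_{B,j})_j$, and let $\psi$ be the first coordinate. Then
\ref{conv}(a) holds, and $\nu_{\psi(X_I)}=\nu$.

Fix finitely many pairs $(B,j)$ and $\eps>0$. We approximate the joint
law of the corresponding $Jh_{B,j}$ in three steps, each with an error
less than $\eps$ in $\rho_2$.

First, replace $J$ by $J_m$ with $m$ large.

Second, $H_m'$ is the tensor product of $L^2(\R^d)$, for the position,
and a separable space, for the shape and colour. A basis of the latter
turns $\Gamma_m$ into a finite or infinite sequence of independent white
noises $w_1,w_2,\dots$ on $\R^d$. A cluster contained in $B$ has its
position in $B$, so $J_mh_{B,j}$ depends only on the restrictions of the
$w_k$ to $B$. Approximate it in $L^2$ by a bounded continuous function
of finitely many $w_k(B')$, with dyadic boxes $B'\subset B$. Use the
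same function for all translates of $B$.

Third, index the cells by $z\in\mathbb Z^d$ and replace $w_k(B')$ by
\[
2^{-nd/2}\sum_z\tau_z\tau_{z+ke_1},
\]
where $e_1=(1,0,\dots,0)$ and the sum is over those $z$ for which both
cells lie in $B'$. (Products of neighbouring signs are used for this
purpose in \cite[Sect.~1]{SF}.) The variables $\tau_z\tau_{z+ke_1}$,
$k\ge1$, are centred and orthonormal. By the central limit theorem for
bounded fields with finite range of dependence, the sums converge
jointly in law to the $w_k(B')$. So the third error is less than $\eps$
for all large $n$.

This defines the selected coordinates of $X_B^{(n)}$, for the selected
boxes and their lattice translates, as functions of the signs in the
box. Set all other coordinates to $0$. Now let the finite set of pairs
exhaust all pairs, and let $\eps\to0$, slowly enough as $n\to\infty$.
Then every finite family of coordinates converges in $\rho_2$. This
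gives \ref{conv}(b) and $c_n\to1$. By (a), the law of $S_n$ converges
to~$\nu$.

(d) In the models of (c), truncate $\psi$ and normalize it. The
resulting unit vectors $g$ tend to $f=\psi(X_I)$ in $L^2$ as the
truncation level grows, and
$|\nu_f(\cN)-\nu_g(\cN)|\le2\|f-g\|$ for every Borel
$\cN\subset\cC$.
\end{proof}

\begin{note}
Parts (a) and (b) contain Theorem~4.2 of \cite{frame}. There $d=1$, $G$
is an undergroup, $X_{[s,t)}=X_{s,t}$, and $\psi$ is bounded. Condition
\ref{conv}(b) follows from the convergence of the convolution
semigroups, independence, and the continuity of the product. By
\cite[1.1(d), 2.1(b)]{frame}, $X_{s,t}$ is continuous in probability,
which gives \ref{conv}(a) and the continuity required in \ref{noise}(c).
\end{note}

\begin{note}
Convergence statements like (a), with no algebraic structure on $G$,
appear in \cite[Sect.~3]{SF} and, for percolation, in
\cite[Sect.~10]{GPS}. The factorization behind (b) is known for $d=1$,
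see \cite{unitary,Lie}. We included the proofs in order to have both
directions in one setting.
\end{note}

\begin{note}
The properties of the limit listed in \cite[4.2(b,c)]{frame} are not
sufficient. They are shared by $S=\{U\}$ with $U$ singular and
non-atomic, which violates (A3), and by $S=\{U,U+\frac12\}$ with $U$
uniform on $[0,\frac12]$, which violates (A2). As a bound on size,
however, zero Lebesgue measure is optimal. By Example~\ref{jitter},
every compact null set in $(0,1)$ is a limit of spectral sets, up to a
random bi-Lipschitz distortion arbitrarily close to the identity.
\end{note}

\begin{note}
Part (c) needs unbounded observables. If $S$ is almost surely a single
point, then $\psi(X_I)$ is linear, hence infinitely divisible and
nonconstant, hence unbounded. Also, the models of (c) converge in the
sense of Definition~\ref{conv}. We do not claim that they can always be
given the undergroup structure of \cite{frame}.
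\end{note}

\begin{thebibliography}{99}

\bibitem{Bah} R.R.~Bahadur, ``Measurable subspaces and subalgebras'',
Proc.\ Amer.\ Math.\ Soc.\ \textbf{6} (1955), 565--570.

\bibitem{EF} T.~Ellis, O.N.~Feldheim, ``The Brownian web is a
two-dimensional black noise'', arXiv:1203.3585.

\bibitem{GGH} S.~Ganguly, V.~Ginsburg, Z.~Himwich, ``Temperature chaos
in directed polymers'', arXiv:2607.18194.

\bibitem{GPS} C.~Garban, G.~Pete, O.~Schramm, ``The Fourier spectrum of
critical percolation'', Acta Math.\ \textbf{205} (2010), 19--104.

\bibitem{Lie} V.~Liebscher, ``Random sets and invariants for (type II)
continuous tensor product systems of Hilbert spaces'', Mem.\ Amer.\
Math.\ Soc.\ \textbf{199} (2009); arXiv:math/0306365.

\bibitem{McL} D.L.~McLeish, ``Dependent central limit theorems and
invariance principles'', Ann.\ Probab.\ \textbf{2} (1974), 620--628.

\bibitem{PT} J.~Palis, F.~Takens, \emph{Hyperbolicity and sensitive
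chaotic dynamics at homoclinic bifurcations}, Cambridge University
Press, 1993.

\bibitem{SS} O.~Schramm, S.~Smirnov, ``On the scaling limits of planar
percolation'', Ann.\ Probab.\ \textbf{39} (2011), 1768--1814.

\bibitem{unitary} B.~Tsirelson, ``Unitary Brownian motions are
linearizable'', arXiv:math/9806112.

\bibitem{coefs} B.~Tsirelson, ``Fourier-Walsh coefficients for a
coalescing flow (discrete time)'', arXiv:math/9903068.

\bibitem{frame} B.~Tsirelson, ``Scaling limit of Fourier-Walsh
coefficients (a framework)'', arXiv:math/9903121.

\bibitem{sets} B.~Tsirelson, ``From random sets to continuous tensor
products: answers to three questions of W.~Arveson'',
arXiv:math/0001070.

\bibitem{SF} B.~Tsirelson, ``Scaling limit, noise, stability'', Lecture
Notes in Math.\ \textbf{1840}, Springer, 2004, 1--106; cited with the
numbering of arXiv:math/0301237.

\bibitem{TV} B.S.~Tsirelson, A.M.~Vershik, ``Examples of nonlinear
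continuous tensor products of measure spaces and non-Fock
factorizations'', Rev.\ Math.\ Phys.\ \textbf{10} (1998), 81--145.

\bibitem{WW} J.~Warren, S.~Watanabe, ``On spectra of noises associated
with Harris flows'', arXiv:math/0307287.

\end{thebibliography}

\end{document}
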